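\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage{algpseudocode}
\algtext*{EndWhile}
\algtext*{EndFor}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\congest}{\textsc{Congest}}
\newcommand{\Relay}{\textsc{Relay}}
\newcommand{\hops}{\mathrm{hops}}
\newcommand{\depth}{\mathrm{depth}}
\newcommand{\load}{\mathrm{load}}
\newcommand{\key}{\mathrm{key}}

\begin{document}

\title{Deterministic All Pairs Shortest Paths in Near-Linear Rounds\\ in the \congest{} Model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that exact weighted all pairs shortest paths (APSP) can be computed deterministically in $O(n\log^2 n)$ rounds in the \congest{} model. The graph may be directed or undirected, and its weights may be any reals that create no negative cycle. The best earlier deterministic bound was $\tilde O(n^{4/3})$, due to Agarwal and Ramachandran~\cite{AR20}, who asked whether the randomized $\tilde O(n)$ bound of Bernstein and Nanongkai~\cite{BN19} can be matched. Our result answers this question and is within a factor $O(\log^2 n)$ of the $\Omega(n)$ lower bound.

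The main component is a deterministic replacement for the random filtered broadcast of~\cite{BN19}. Distance values travel along heavy paths of shortest path trees. Since nobody knows in advance how far a value will remain useful, we reserve a prefix of every path before sending anything. The prefixes are short enough to keep the congestion low, and long enough for a potential function to fall by a constant factor in each iteration.
\end{abstract}

\section{Introduction}\label{sec:intro}

In the distributed APSP problem, a weighted graph $G=(V,E)$ on $n$ nodes serves both as the input and as the communication network. Each node $v$ has to learn, for every source $a\in V$, the exact distance from $a$ to $v$ and the last edge of a shortest path. We work in the \congest{} model (Section~\ref{sec:model}), where this task needs $\Omega(n)$ rounds~\cite{CKP17}.

\paragraph{Overview of our contributions.}
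Randomized algorithms have been within a polylogarithmic factor of the lower bound since the work of Bernstein and Nanongkai~\cite{BN19}. To our knowledge, the best deterministic bound has remained the $\tilde O(n^{4/3})$ of Agarwal and Ramachandran~\cite{AR20}; see Table~\ref{table}. Agarwal~\cite{Aga23} reached $\tilde O(n)$ deterministic rounds when there are at most $\sqrt n$ sources. Whether this is possible for all $n$ sources is raised as an open problem in~\cite{BN19,AR20,GT24}. We show that it is.

\begin{table}[ht]
\centering\small
\caption{Bounds for exact weighted APSP in the \congest{} model.}\label{table}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|l|c|c|c|c|}
\hline
Reference & Weights & Type & Directed graphs & Rounds\\ \hline
Elkin~\cite{Elkin17} & arbitrary & randomized & no & $\tilde O(n^{5/3})$\\
Huang et al.~\cite{HNS17} & integer & randomized & yes & $\tilde O(n^{5/4})$\\
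Bernstein, Nanongkai~\cite{BN19} & arbitrary & randomized & yes & $\tilde O(n)$\\
Agarwal et al.~\cite{ARKP18} & arbitrary & deterministic & yes & $\tilde O(n^{3/2})$\\
Agarwal, Ramachandran~\cite{AR20} & arbitrary & deterministic & yes & $\tilde O(n^{4/3})$\\ \hline
\textbf{This paper} & \textbf{arbitrary} & \textbf{deterministic} & \textbf{yes} & $O(n\log^2 n)$\\ \hline
\end{tabular}
\end{table}

The algorithms of~\cite{HNS17,ARKP18,AR20} go back to a scheme of Ullman and Yannakakis~\cite{UY91}: compute the shortest paths with few edges, choose a small \emph{blocker set} that meets the longer ones, and join the pieces at blocker nodes. The expensive part is the joining. In the formulation of~\cite{BN19}, we have sources $A$ and intermediate nodes $B$. Each $b\in B$ knows its distance from every $a\in A$, and each node $v$ knows its distance from every $b\in B$. Node $v$ wants the best route from each $a$ through $B$. Our algorithm has two components.

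\subparagraph*{(1) Deterministic Filtered Broadcast.}
Bernstein and Nanongkai observed that a node need not forward the value of a pair $(a,b)$ once it has seen a better value for the same source $a$. They use random sampling to make this filter effective, and random delays to handle all sources at once. These steps are hard to derandomize because the communication pattern depends on the very distances being computed.

We keep the filter, but fix the pattern in advance. The shortest path tree of each $b$ is cut into heavy paths~\cite{ST83}, and values wait at the heads of these paths. In one iteration we reserve a prefix of every path, so that $O(|A|\log n)$ values pass through each node, and we send every value through its whole prefix. A value can be discarded unless it turns out to be the best one for its source at \emph{every} node it visits. A node has only one best value per source, and the prefixes are chosen so that this leaves room for few survivors. After $O(\log n)$ iterations no value is left. This procedure, \Relay{}, takes $\tilde O(n)$ rounds for any $A$ and $B$.

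\subparagraph*{(2) Hop Doubling with Two Blocker Sets.}
A call to \Relay{} with $A=B=V$ doubles the number of hops up to which all distances are known. Repeating it already gives $O(n\log^3 n)$ rounds. We save another logarithmic factor with two blocker sets. The first, of size $O(n/\log n)$, replaces $V$ during the doubling. The second, of size $O(\log^2 n)$, takes care of paths with more than $n/\log n$ edges.

\begin{theorem}\label{thm:main}
Let $G$ be a directed or undirected graph with $n$ nodes, real edge weights and no negative cycle. APSP on $G$ can be solved deterministically in $O(n\log^2 n)$ rounds in the \congest{} model, even if in each round a node must send the same message to all of its neighbors. If local computation is restricted to polynomial time, then $O(n\log^3 n)$ rounds suffice.
\end{theorem}

\begin{algorithm}[t]
\caption{Overall APSP Algorithm}\label{alg:main}
\begin{algorithmic}[1]
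\Statex Parameters: $\lambda=\lceil\log_2 n\rceil$, $K=\lambda^2$, $H=\lceil n/\lambda\rceil$
\State \textbf{For each $a\in V$ in turn:} run $2K$ rounds of Bellman--Ford from $a$.\label{s:bf}
\State Compute a $K$-blocker set $Q$ of size $O(n/\log n)$ (Section~\ref{sec:blocker}).\label{s:Q}
\State Set $h\gets 2K$. \textbf{While $h<H$:} run $\Relay(Q,Q,h)$ and set $h\gets\min\{2h-K,H\}$.\label{s:double}
\State Run $\Relay(V,Q,H)$ (Section~\ref{sec:relay}).\label{s:all}
\State Compute an $H$-blocker set $Q'$ of size $O(\log^2 n)$ (Section~\ref{sec:blocker}).\label{s:Q2}
\State \textbf{For each $c\in Q'$ in turn:} run $n$ rounds of Bellman--Ford from $c$, and let $c$ broadcast $d(a,c)$ for all $a\in V$.\label{s:long}
\State \textbf{Locally at $v$:} set $d(a,v)\gets\min\{d(a,v),\ \min_{c\in Q'}(d(a,c)+d(c,v))\}$ for all $a\in V$.\label{s:local}
\State Every node announces its $n$ estimates and determines the last edges.\label{s:last}
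\end{algorithmic}
\end{algorithm}

\paragraph{Derandomizing Distributed Schedules.}
Random delays~\cite{LMR94,Gha15} are the usual way to run many distributed algorithms together. Ghaffari and Trygub~\cite{GT24} gave a second $\tilde O(n)$-round APSP algorithm, in which they are the only use of randomness. Haeupler et al.~\cite{HPRSZ24} schedule packets deterministically on paths from a fixed polynomial-size family, completing a constant fraction of the packets in each phase. Their routing tables are built from global knowledge of the network.

We do not solve the general deterministic scheduling problem. Our reservations ensure that each node knows its own part of the communication pattern beforehand. In that case good delays can be found with standard tools of Newman~\cite{New91} and Nisan~\cite{Nis94}. The reservations use the fact that few nodes can be heavily loaded, which also underlies the bottleneck nodes of~\cite{HNS17,AR20}.

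\subparagraph*{Roadmap.}
Section~\ref{sec:overall} proves Theorem~\ref{thm:main} from the guarantees of its subroutines. Section~\ref{sec:blocker} constructs the blocker sets, and Section~\ref{sec:relay} presents \Relay{}. Appendix~\ref{sec:appendix} contains the communication and derandomization tools.

\subsection{\congest{} Model}\label{sec:model}

We use the model of~\cite{AR20}, restricted to one outgoing message per node and round. Nodes have distinct $O(\log n)$-bit identifiers and unbounded computational power, and they initially know only their incident edges. Communication takes place in synchronous rounds on the underlying undirected graph, which is connected. An undirected input edge counts as two opposite directed edges.

In a round, each node may \emph{announce} one message, which all of its neighbors receive. We use the word \emph{broadcast} for making information known to the whole network. A message has $O(1)$ words, and a word is an $O(\log n)$-bit integer or the weight of a walk with $O(n)$ edges. For polynomially bounded integer weights, messages therefore have $O(\log n)$ bits. Weights are only added and compared, and we count these operations as unit steps when we speak of polynomial time.

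By Lemma~\ref{lem:bc} we may assume that $V=\{1,\dots,n\}$ and that $n$ is known. We also assume that $n$ exceeds a suitable constant, since otherwise we can run Bellman--Ford from every source. Throughout, $\lambda$, $K$ and $H$ are as in Algorithm~\ref{alg:main}.

\section{Overall APSP Algorithm}\label{sec:overall}

The \emph{length} of a walk is the pair (total weight, number of edges). Lengths are added coordinatewise and compared lexicographically, so every cycle has positive length. Let $\delta(u,v)$ be the least length of a walk from $u$ to $v$, and let $\hops(u,v)$ be its second coordinate. Both are $\infty$ if there is no such walk. A \emph{shortest path} is a walk of length $\delta(u,v)$. It is simple, it has exactly $\hops(u,v)$ edges, and its subpaths are shortest paths. We say that $c$ lies \emph{between} $u$ and $v$ if $\delta(u,c)+\delta(c,v)=\delta(u,v)<\infty$. Shortest paths need not be unique.

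For each source $a$, node $v$ keeps an estimate $d(a,v)$, which is $\infty$ or the length of some walk from $a$ to $v$. Initially $d(a,a)=(0,0)$ and all other estimates are $\infty$. Estimates never increase.

\begin{definition}
A set $S\subseteq V$ is \emph{$h$-exact} if $d(a,v)=\delta(a,v)$ whenever $a\in S$ and $\hops(a,v)\le h$.
\end{definition}

This is the $h$-hop accuracy of~\cite{BN19}. Running $h$ rounds of Bellman--Ford from $a$ makes $\{a\}$ $h$-exact. The next definition adapts the blocker sets of~\cite{King99,ARKP18}.

\begin{definition}
A set $Q\subseteq V$ is an \emph{$h$-blocker set} if, whenever $h\le\hops(u,v)<\infty$, some $c\in Q$ lies between $u$ and $v$ and has $\hops(u,c)\le h$.
\end{definition}

Steps~\ref{s:double} and~\ref{s:all} of Algorithm~\ref{alg:main} rely on the following result, which is proved in Section~\ref{sec:relay}.

\begin{theorem}\label{thm:relay}
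Let $A,B\subseteq V$ and $1\le h\le n$ be known to all nodes, and let $B$ be $h$-exact. Then $\Relay(A,B,h)$ runs deterministically in
\[
O\big(n\log n+(|A|+|B|)\log^2 n+h\log^3 n\big)
\]
rounds and has the following effect. Let $a\in A$ and $v\in V$. Suppose that some $b\in B$ between $a$ and $v$ has $\hops(b,v)\le h$ and had $d(a,b)=\delta(a,b)$ before the call. Then $d(a,v)=\delta(a,v)$ after the call.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Correctness.} After Step~\ref{s:bf} the set $V$ is $2K$-exact, so Lemma~\ref{lem:Q} applies in Step~\ref{s:Q}.

We claim that $Q$ is $h$-exact whenever the loop condition in Step~\ref{s:double} is tested. This is true for $h=2K$. Assume it for some $h\ge 2K$, and consider $a\in Q$ and $v$ with $h<\hops(a,v)\le 2h-K$. Take $u$ between $a$ and $v$ with $\hops(a,u)=h-K$. Since $\hops(u,v)>K$, some $c\in Q$ lies between $u$ and $v$ and has $\hops(u,c)\le K$. Then $c$ lies between $a$ and $v$, and $h-K\le\hops(a,c)\le h$. It follows that $d(a,c)=\delta(a,c)$ and $\hops(c,v)\le h$. By Theorem~\ref{thm:relay} the call makes $d(a,v)$ exact, which proves the claim. In particular, $Q$ is $H$-exact after Step~\ref{s:double}.

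Now let $a\in V$ and $K\le\hops(a,v)\le H$. Some $c\in Q$ between $a$ and $v$ has $\hops(a,c)\le K$. Thus $d(a,c)$ is exact and $\hops(c,v)\le H$, so Step~\ref{s:all} makes $d(a,v)$ exact. Hence $V$ is $H$-exact, and Lemma~\ref{lem:Q2} applies in Step~\ref{s:Q2}.

If $H<\hops(a,v)<\infty$, then some $c\in Q'$ between $a$ and $v$ has $\hops(a,c)\le H$. In Step~\ref{s:long} node $v$ learns $\delta(a,c)$ and $\delta(c,v)$, and in Step~\ref{s:local} it obtains $\delta(a,v)$. All estimates are now exact. In Step~\ref{s:last}, a node $v\ne a$ that is reachable from $a$ picks an edge $(u,v)$ with $\delta(a,u)+(w(u,v),1)=\delta(a,v)$, where $w$ is the weight function.

\emph{Rounds.} Steps~\ref{s:bf}, \ref{s:Q} and~\ref{s:Q2} take $O(n\log^2 n)$ rounds (Lemmas~\ref{lem:Q} and~\ref{lem:Q2}). In Step~\ref{s:double} the quantity $h-K$ doubles from one call to the next. So there are $O(\log n)$ calls, and their values of $h$ sum to $O(H)$. Since $|Q|=O(n/\log n)$, each call costs $O(n\log n+h\log^3 n)$, for a total of
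\[
O(n\log^2 n+H\log^3 n)=O(n\log^2 n).
\]
The single call in Step~\ref{s:all} obeys the same bound. Step~\ref{s:long} costs $O(n|Q'|)=O(n\log^2 n)$ rounds by Lemma~\ref{lem:bc}, and Step~\ref{s:last} costs $n$ rounds. A call to \Relay{} raises the largest number of edges in a finite estimate by at most $h$. Thus all estimates are lengths of walks with $O(n)$ edges, and they fit into a message.

\emph{Local computation.} The only subroutine that needs more than polynomial time is Lemma~\ref{lem:derand}(a). It is used $O(\log n)$ times in each call to \Relay{} and $O(1)$ times elsewhere, so $O(\log^2 n)$ times in all. Replacing it by Lemma~\ref{lem:derand}(b) gives $O(n\log^3 n)$ rounds.
\end{proof}

\section{Computing the Blocker Sets}\label{sec:blocker}

Both this section and the next work with the following trees. We do not require different trees to be consistent with one another.

\begin{definition}
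An \emph{$h$-tree collection} for $S\subseteq V$ consists of an out-tree $T_b$ in $G$ of depth at most $h$ for each root $b\in S$. Each $v\in T_b$ knows its parent, its children, its depth $\depth_b(v)$ and the length $\ell_b(v)$ of its tree path from $b$. Every $v$ with $\hops(b,v)\le h$ belongs to $T_b$ and has $\ell_b(v)=\delta(b,v)$.
\end{definition}

In a \emph{downward sweep}, every node announces one message for each tree that contains it, after hearing the message of its parent in that tree. In an \emph{upward sweep} it does so after hearing from its children. Lemma~\ref{lem:trees} shows that if $S$ is $h$-exact, then a collection can be built in $O(n+h\log n)$ rounds, after which each sweep costs $O(|S|+h\log n)$ rounds.

Call a tree path from a root to a node of depth $h$ a \emph{full path}. A collection has at most $n^2$ full paths.

\begin{lemma}\label{lem:hit}
A set that meets every full path of an $h$-tree collection for $V$ is an $h$-blocker set.
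\end{lemma}
\begin{proof}
Let $h\le\hops(u,v)<\infty$, and take $y$ between $u$ and $v$ with $\hops(u,y)=h$. The path to $y$ in $T_u$ is a shortest path, so it is full and contains a node $c$ of the set. This node lies between $u$ and $v$, and $\hops(u,c)\le h$.
\end{proof}

\begin{lemma}\label{lem:Q}
If $V$ is $K$-exact, then all nodes can learn a $K$-blocker set of size $O(n/\log n)$ in $O(n\log^2 n)$ rounds.
\end{lemma}
\begin{proof}
Build a $K$-tree collection for $V$. For $i=0,\dots,K-1$, every node announces its $i$-th ancestor in each tree, and thereby its children learn their $(i+1)$-st ancestors. After these $nK$ rounds, each full path is known to its last node.

Let $\rho=\lfloor\lambda/4\rfloor$, give each node $v$ a variable $z_v\in\{1,\dots,\rho\}$, and put $Q=\{v:z_v=1\}$. For independent uniform values, $Q$ misses a given full path with probability at most $e^{-K/\rho}\le n^{-4}$. Also, $|Q|>4n/\rho$ has probability at most $1/4$ by Markov's inequality. These events are tests in the sense of Appendix~\ref{sec:derand}. The test for a path is held by its last node, and the size test by node $1$. The expected number of failures is at most $n^{-2}+1/4\le1/2$. Lemma~\ref{lem:derand} finds an assignment with no failure, and Lemma~\ref{lem:hit} applies.
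\end{proof}

The paths for the second set are too long to collect, so we use the greedy rule of~\cite{King99,ARKP18}.

\begin{lemma}\label{lem:Q2}
If $V$ is $H$-exact, then all nodes can learn an $H$-blocker set of size $O(\log^2 n)$ in $O(n\log^2 n)$ rounds.
\end{lemma}
\begin{proof}
Build an $H$-tree collection for $V$ and start with $Q'=\emptyset$. The \emph{score} of a node is the number of full paths that contain it and avoid $Q'$. A downward sweep tells each node whether its tree path meets $Q'$, and an upward sweep then yields the scores. We broadcast all scores and, unless they are all zero, add to $Q'$ the smallest node of maximum score. One such step takes $O(n+H\log n)=O(n)$ rounds.

A full path has more than $n/\lambda$ nodes. By averaging, the chosen node lies on at least a $1/\lambda$ fraction of the full paths not yet met. As $n^2(1-1/\lambda)^{2\lambda^2}<1$, no such path remains after $2\lambda^2$ steps. Now apply Lemma~\ref{lem:hit}.
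\end{proof}

\section{An $\tilde O(n)$ Rounds Algorithm for Steps~\ref{s:double} and~\ref{s:all} of Algorithm~\ref{alg:main}}\label{sec:relay}

This section proves Theorem~\ref{thm:relay}. We may assume that $A$ and $B$ are nonempty. Put $k=|A|$ and $L=\lambda+1$, and fix an $h$-tree collection for $B$. For $a\in A$ and $b\in B$, let $x(a,b)$ be the value of $d(a,b)$ at the start of the call. It is known to $b$.

\subparagraph*{Offers and Holders.}
The \emph{offer} of a pair $(a,b)$ with $x(a,b)<\infty$ is the message $\langle a,b,x(a,b)\rangle$. A node $v\in T_b$ that receives it computes
\[
\key_a(b,v)=\big(x(a,b)+\ell_b(v),\ \depth_b(v),\ b\big).
\]
Keys are compared lexicographically. The \emph{holder} of $(a,v)$ is the node $b$ with the smallest key among all offers for source $a$ that $v$ has received so far. Thus each pair $(a,v)$ has at most one holder.

\subparagraph*{Heavy Paths and Tokens.}
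In each tree, every non-leaf node marks the edge to a child with the largest subtree, with ties broken by identifiers. The marked edges partition the nodes of the tree into \emph{heavy paths}, some of which may be single nodes. Heavy paths of different trees are regarded as different objects. The \emph{head} of a heavy path $P$ is its node nearest the root. The \emph{weight} $\mu(P)$ is the square of the number of nodes in the subtree of the head. A heavy path $P'$ \emph{hangs from} $P$ if both are in the same tree and the parent of the head of $P'$ lies on $P$. One upward and one downward sweep give each node its neighbors on its heavy paths and the weights of these paths.

\begin{lemma}\label{lem:heavy}
The heavy paths that hang from $P$ have total weight at most $\mu(P)/2$.
\end{lemma}
\begin{proof}
Let the subtree of the head of $P$ have $\sigma$ nodes. The subtrees of the heads of the hanging paths are disjoint parts of it. Each has at most $\sigma/2$ nodes, because its root has a sibling whose subtree is at least as large. So the squares of their sizes sum to at most $\sigma\cdot\sigma/2$.
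\end{proof}

A \emph{token} is a pair $(a,P)$, where $a\in A$ and $P$ is a heavy path of some $T_b$. It is stored at the head of $P$ and carries the offer of $(a,b)$. It \emph{holds} a node $v\in P$ if $b$ is the holder of $(a,v)$. A token is \emph{live} from its creation until its deletion. Let $m(P)\le k$ be the number of live tokens on $P$, and define the potential
\[
\Phi=\sum_P m(P)\,\mu(P).
\]

Algorithm~\ref{alg:relay} gives the procedure. Each iteration reserves a possibly empty prefix $R(P)$ of every heavy path $P$. We write $R^+(P)$ for $R(P)$ extended by the next node of $P$, if there is one. The nodes of $R(P)$ transmit the offers, and the nodes of $R^+(P)$ receive them. If $R(P)$ is empty, then $R^+(P)$ consists of the head, which has the offers already. Only Step~\ref{r:send} counts as receiving an offer, and only at the nodes of $R^+(P)$.

\begin{algorithm}[ht]
\caption{$\Relay(A,B,h)$}\label{alg:relay}
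\begin{algorithmic}[1]
\State Build an $h$-tree collection for $B$ and its heavy paths.\label{r:setup}
\State For all $a\in A$ and $b\in B$ with $x(a,b)<\infty$, create the token $(a,P)$, where $P$ is the heavy path of $T_b$ with head $b$.
\While{$\Phi>0$}
\State Compute the reservations $R(P)$ by Algorithm~\ref{alg:reserve}.\label{r:reserve}
\State Deliver the offer of each live token $(a,P)$ to the nodes of $R^+(P)$, and update the holders.\label{r:send}
\State For each $a\in A$, every node $v$ announces the offer of the holder of $(a,v)$, if there is one.\label{r:announce}
\State Keep a live token $(a,P)$ if $R(P)\ne P$ and it holds all nodes of $R^+(P)$. Otherwise delete it.\label{r:delete}
\State For each $a\in A$ and each heavy path $P'$ of a tree $T_b$ whose head has a parent $u$: create $(a,P')$ if $b$ is the holder of $(a,u)$ and this token has never been created before.\label{r:create}
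\EndWhile
\State \textbf{Locally at $v$:} if $(a,v)$ has a holder $b$, set $d(a,v)\gets\min\{d(a,v),\,x(a,b)+\ell_b(v)\}$.\label{r:final}
\end{algorithmic}
\end{algorithm}

\subsection{Computing the Reservations}

Algorithm~\ref{alg:reserve} starts from the whole paths and shortens them in $L$ levels. The set $Z_j$ contains the nodes that may still be overloaded at level $j$. Each path gets a budget $\theta_j(P)$, proportional to its weight, for the number of such nodes that it may use.

\begin{algorithm}[ht]
\caption{Computing the Reservations}\label{alg:reserve}
\begin{algorithmic}[1]
\State $Z_0\gets V$, and $R_0(P)\gets P$ for every heavy path $P$.
\For{$j=0,\dots,L-1$}
\State $\theta_j(P)\gets 4Lk\cdot\dfrac{n}{2^j}\cdot\dfrac{\mu(P)}{\Phi}$
\State $R_{j+1}(P)\gets$ the longest prefix of $R_j(P)$ with at most $\theta_j(P)$ nodes in $Z_j$.
\State $\load_{j+1}(v)\gets\sum_{P:\,v\in R_{j+1}(P)}m(P)$
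\State $Z_{j+1}\gets\{v\in Z_j:\load_{j+1}(v)>8Lk\}$
\EndFor
\State $R(P)\gets R_L(P)$
\end{algorithmic}
\end{algorithm}

Once $\Phi$ is known to all nodes, a level takes one downward sweep. Each node of $P$ passes to its successor the number $m(P)$ and the number of nodes of $Z_j$ seen so far on $P$. Every node $v$ can then tell which prefixes $R_{j+1}(P)$ contain it. It computes $\load_{j+1}(v)$ and its own membership in $Z_{j+1}$ locally.

\begin{lemma}\label{lem:load}
We have $|Z_j|\le n/2^j$ for $0\le j\le L$, and $\load_L(v)\le 8Lk$ for every node $v$.
\end{lemma}
\begin{proof}
The bound on $|Z_0|$ is trivial. For $0\le j<L$,
\[
\sum_{v\in Z_j}\load_{j+1}(v)=\sum_P m(P)\,|R_{j+1}(P)\cap Z_j|\le\sum_P m(P)\,\theta_j(P)=4Lk\cdot\frac{n}{2^j}.
\]
Each node of $Z_{j+1}$ contributes more than $8Lk$ to the left side, so $|Z_{j+1}|\le n/2^{j+1}$. Since $2^L>n$, the set $Z_L$ is empty. Every node $v$ therefore lies in $Z_j\setminus Z_{j+1}$ for some $j$, and then $\load_{j+1}(v)\le 8Lk$. Later levels only shorten the prefixes, so the load of $v$ does not grow.
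\end{proof}

\subsection{Round Complexity of Algorithm~\ref{alg:relay}}

The next lemma is the central point of the analysis. It needs no assumption on the values $x(a,b)$ or on the order in which offers arrive.

\begin{lemma}\label{lem:potential}
An iteration that starts with potential $\Phi$ ends with potential at most $3\Phi/4$.
\end{lemma}
\begin{proof}
We give the token $(a,P)$ the weight $\mu(P)$, and bound kept tokens and new tokens separately.

Suppose that $(a,P)$ is kept in Step~\ref{r:delete}. Then $R(P)\ne P$, so there is a last level $j$ with $R_{j+1}(P)\ne R_j(P)$. Assign the token to this level. We have $R(P)=R_{j+1}(P)$, so $R^+(P)$ is a longer prefix of $R_j(P)$. By the maximality of $R_{j+1}(P)$, it contains more than $\theta_j(P)$ nodes of $Z_j$. The token holds all of them.

For fixed $a$ and $v$, at most one token with source $a$ holds $v$. Indeed, $(a,v)$ has at most one holder $b$, and $v$ lies on exactly one heavy path of $T_b$. Summing over the kept tokens assigned to level $j$ and using Lemma~\ref{lem:load}, we get
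\[
\sum_{(a,P)}\theta_j(P)\le k\,|Z_j|\le k\cdot\frac{n}{2^j}.
\]
By the definition of $\theta_j$, these tokens have total weight at most $\Phi/(4L)$. There are $L$ levels, so all kept tokens together weigh at most $\Phi/4$.

Now suppose that $(a,P')$ is created in Step~\ref{r:create}. Let $P'$ hang from $P$ in $T_b$, and let $u\in P$ be the parent of its head. Then $b$ is the holder of $(a,u)$. It was not the holder at the start of the iteration, since otherwise the token would have been created earlier. So $u$ received the offer of $(a,b)$ in this iteration, which means that $(a,P)$ was live at its start. By Lemma~\ref{lem:heavy}, the new tokens weigh at most $\Phi/2$ in total.
\end{proof}

\begin{lemma}\label{lem:rounds}
Algorithm~\ref{alg:relay} terminates in $O(n\log n+(k+|B|)\log^2 n+h\log^3 n)$ rounds.
\end{lemma}
\begin{proof}
The potential is an integer, and initially $\Phi\le k|B|n^2\le n^4$. By Lemma~\ref{lem:potential} there are $O(\log n)$ iterations. Step~\ref{r:setup} costs $O(n+h\log n)$ rounds. We now bound one iteration.

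All nodes learn $\Phi$ in $O(n)$ rounds by Lemma~\ref{lem:bc}. Step~\ref{r:reserve} consists of $L$ sweeps and costs $O(|B|\log n+h\log^2 n)$ rounds.

For Step~\ref{r:send} we apply Lemma~\ref{lem:schedule}, with one job for each pair $(b,i)\in B\times\{1,\dots,k\}$. On every heavy path $P$ of $T_b$ with $m(P)\ge i$, this job forwards the $i$-th live token, in order of source identifiers. Each $v\in R(P)$ announces the offer of that token at time $\depth_b(v)$, and its successor on $P$ accepts it. The heavy paths of $T_b$ are disjoint, so $v$ speaks at most once in each job. From Step~\ref{r:reserve}, node $v$ knows all its jobs and times in advance. By Lemma~\ref{lem:load} it has at most $8Lk$ of them. Hence the step costs $O(n+k\log n+h\log n)$ rounds.

Step~\ref{r:announce} takes $k$ rounds. Afterwards each node knows the holders at its neighbors, together with their offers, so Step~\ref{r:create} is local.

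Step~\ref{r:delete} runs the jobs of Step~\ref{r:send} backwards, at the same cost, with $v\in R(P)$ speaking at time $h-\depth_b(v)$. Node $v$ reports ``delete'' if it is the last node of $P$, if the token fails to hold $v$ or its successor, or if its successor reported ``delete''. Otherwise it reports ``keep''. The report of the head is the required decision. If $R(P)$ is empty, the head just checks whether the token holds it.

An iteration thus costs $O(n+(k+|B|)\log n+h\log^2 n)$ rounds, and the bound follows.
\end{proof}

\subsection{Correctness of Algorithm~\ref{alg:relay}}

Fix $a\in A$ and $v\in V$ that satisfy the hypothesis of Theorem~\ref{thm:relay}. Call $b\in B$ \emph{good} if $x(a,b)+\delta(b,v)=\delta(a,v)$. By hypothesis some good node is within $h$ hops of $v$. Let $b$ be the good node for which $(\hops(b,v),b)$ is lexicographically smallest. Then $v\in T_b$, and the path $\pi$ from $b$ to $v$ in $T_b$ is a shortest path.

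\begin{lemma}\label{lem:wins}
Once a node $u$ on $\pi$ has received the offer of $(a,b)$, node $b$ is the holder of $(a,u)$ and remains so.
\end{lemma}
\begin{proof}
The walk that realizes $x(a,b)$, followed by $\pi$, is a shortest path from $a$ to $v$. Hence $x(a,b)+\ell_b(u)=\delta(a,u)$. Suppose that $\key_a(b',u)<\key_a(b,u)$ for some $b'\in B$. The first entry of a key is the length of a walk from $a$ to $u$, so
\[
x(a,b')+\ell_{b'}(u)=\delta(a,u)\qquad\text{and}\qquad(\depth_{b'}(u),b')<(\depth_b(u),b).
\]
Concatenate the walk that realizes $x(a,b')$, the path from $b'$ to $u$ in $T_{b'}$, and the part of $\pi$ from $u$ to $v$. The result has length $\delta(a,v)$, so its subpaths are shortest paths. Therefore $b'$ is good and $\hops(b',v)=\depth_{b'}(u)+\hops(u,v)$. Since also $\hops(b,v)=\depth_b(u)+\hops(u,v)$, we obtain $(\hops(b',v),b')<(\hops(b,v),b)$. This contradicts the choice of $b$.
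\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:relay}]
The round bound is Lemma~\ref{lem:rounds}. Let $P_1,\dots,P_r$ be the heavy paths of $T_b$ that $\pi$ meets, in order. The path $\pi$ meets $P_i$ in a prefix. Let $u_i$ be the last node of this prefix, so that $u_r=v$.

The token $(a,P_1)$ is created at the start. Suppose that $(a,P_i)$ is created at some point. No token is live at termination, so it is deleted in some iteration. In that iteration either $R(P_i)=P_i$, or the token fails to hold some node of $R^+(P_i)$. In the second case that node has received the offer, so by Lemma~\ref{lem:wins} it is not on $\pi$, and it comes after $u_i$ on $P_i$. In both cases $u_i\in R^+(P_i)$. By Lemma~\ref{lem:wins}, $b$ is the holder of $(a,u_i)$ from then on. If $i<r$, then Step~\ref{r:create} creates $(a,P_{i+1})$, unless it was created earlier.

By induction, $b$ is the final holder of $(a,v)$. Step~\ref{r:final} sets $d(a,v)=x(a,b)+\ell_b(v)=\delta(a,v)$.
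\end{proof}

\section{Conclusion}

Exact weighted APSP has deterministic round complexity $\tilde\Theta(n)$ in the \congest{} model, so randomization can save at most a factor $O(\log^2 n)$ in the worst case. We have not determined the exact order of growth. It remains open whether $O(n)$ rounds suffice, and we do not know this even for randomized algorithms. Also, like~\cite{AR20} and unlike~\cite{BN19}, our algorithm sends messages against the direction of edges. We do not know a near-linear deterministic algorithm that avoids this.

\appendix
\section{Appendix}\label{sec:appendix}

\subsection{Broadcast Primitives}

The following facts are standard~\cite{Pel00}. They are obtained by pipelining on a BFS tree. In each round a node sends at most one item to its parent and one common item to its children, so a single announcement suffices.

\begin{lemma}\label{lem:bc}
Each of the following can be done deterministically in $O(n)$ rounds:
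\begin{enumerate}
\item[(i)] building a BFS tree and making all identifiers known to all nodes;
\item[(ii)] broadcasting $O(n)$ words, which may start at arbitrary nodes;
\item[(iii)] making the sum of $n$ vectors known to all nodes, where each node has one vector of at most $n$ integers of $O(\log n)$ bits.
\end{enumerate}
\end{lemma}

\subsection{Searching a Small Sample Space}\label{sec:derand}

\begin{lemma}\label{lem:search}
Suppose that all nodes know a list of $F\le n^{O(1)}$ candidates, and that each node assigns a nonnegative integer cost to each candidate. If the sum of all costs is less than $F$, then all nodes can agree on a candidate of total cost zero in $O(n)$ rounds.
\end{lemma}
\begin{proof}
Split the list into at most $n$ blocks of size at most $\lceil F/n\rceil$, and find the total cost of each block by Lemma~\ref{lem:bc}(iii). Some block has cost less than its size. Continue with the first such block. After $O(1)$ repetitions a single candidate remains, and its cost is less than $1$.
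\end{proof}

Consider variables $z_1,\dots,z_J\in\{1,\dots,\rho\}$. A \emph{test} is given by sets $Y_1,\dots,Y_J\subseteq\{1,\dots,\rho\}$ and $\Lambda\subseteq\{0,\dots,J\}$. It \emph{fails} if $|\{j:z_j\in Y_j\}|\in\Lambda$. Part (a) below uses Newman's sampling argument~\cite{New91}, and part (b) follows Nisan~\cite{Nis94}.

\begin{lemma}\label{lem:derand}
Let $J,\rho,N\le n^{O(1)}$ be known to all nodes. Suppose that the nodes hold at most $N$ tests in total, and that the expected number of failures under independent uniform values is at most $1/2$. Then all nodes can deterministically agree on an assignment with no failure
\begin{enumerate}
\item[(a)] in $O(n)$ rounds, or
\item[(b)] in $O(n\log n)$ rounds with polynomial local computation.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) There are at most $2^{\tau}$ possible tests, where $\tau=J\rho+J+1$. Draw $F=8N^2\tau$ independent uniform assignments. For a fixed test with failure probability $p$, Hoeffding's inequality shows that the test fails on more than a $p+1/(4N)$ fraction of them with probability at most $e^{-2F/(4N)^2}=e^{-\tau}$. By a union bound, some list of $F$ assignments avoids this event for every possible test.

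Each node finds the lexicographically first such list by exhaustive search. This needs no communication, because the list depends only on $J$, $\rho$ and $N$. The average number of failures over the list is at most $1/2+1/4<1$. Apply Lemma~\ref{lem:search}, where the cost at a node is the number of its tests that fail.

(b) Add dummy variables so that $J=2^r$ with $r\ge1$. Put $N'=NJ(J+1)^2$ and $\varepsilon=1/(8rN')$. Let $M$ be the least prime larger than $\max\{N'/\varepsilon^2,\,8NJ\rho\}$, so that $M\le n^{O(1)}$. Identify $\mathbb F_M$ with $\{0,\dots,M-1\}$, and define
\[
G_0(y)=1+(y\bmod\rho),\qquad G_{i+1}(y)=\big(G_i(y),\,G_i(g_i(y))\big),
\]
where the affine maps $g_0,\dots,g_{r-1}$ on $\mathbb F_M$ are chosen one at a time. Let $D_i$ be the distribution that fills each consecutive block of $2^i$ variables with $G_i(y)$, using an independent uniform seed $y$ for each block. The total variation distance between $D_0$ and the uniform distribution is at most $J\rho/M$. So the expected number of failures under $D_0$ is at most $1/2+1/8$.

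Suppose that $G_i$ is fixed. For a test and a block, the number of indices $j$ in the block with $z_j\in Y_j$ is a function of the seed, and it has at most $J+1$ level sets. Consider a test, two blocks that merge in $D_{i+1}$, and level sets $U$ and $U'$ of the first and second block. Call an affine map $g$ \emph{bad} for this choice if
\[
\Big|\Pr_y[\,y\in U,\ g(y)\in U'\,]-|U||U'|/M^2\Big|>\varepsilon .
\]
The values of a random affine map are uniform and pairwise independent. Thus, as a function of $g$, the probability in the display has mean $|U||U'|/M^2$ and variance at most $1/M$. By Chebyshev's inequality, $g$ is bad with probability at most $1/(\varepsilon^2M)<1/N'$. There are at most $N'$ choices in all, and the node that has the test can check them in polynomial time. Lemma~\ref{lem:search}, applied to the $M^2$ affine maps, finds a map $g_i$ that is bad for no choice.

In passing from $D_i$ to $D_{i+1}$, the joint distribution of the two counts in a merged pair of blocks moves by at most $(J+1)^2\varepsilon$ in total variation. Different pairs are independent, so the failure probability of a test grows by at most $J(J+1)^2\varepsilon$. The expected number of failures under $D_r$ is therefore at most $5/8+rN'\varepsilon=3/4$. A final search among the $M$ assignments $G_r(y)$ completes the proof. We have used $r+1=O(\log n)$ searches.
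\end{proof}

\subsection{Scheduling a Known Communication Pattern}

A \emph{job} is a computation with times $0,\dots,h$ in which each node announces at most one message. This message may depend on the data of the node and on messages of the same job that its neighbors announced at earlier times. The next lemma derandomizes the random delays of~\cite{LMR94}.

\begin{lemma}\label{lem:schedule}
Let $1\le h\le n$ and $1\le C\le n^2$ be known to all nodes, and let there be at most $n^2$ numbered jobs. Suppose that each node $v$ speaks in at most $C$ jobs, and knows in advance each such job $j$ and the time $t_j(v)$ at which it speaks. After $O(n)$ rounds of preparation, all jobs can be executed in $O(C+h\log n)$ rounds. The preparation can be reused for other jobs with the same pattern.
\end{lemma}
\begin{proof}
Let $\rho=\lceil C/\lambda\rceil$, and give job $j$ a delay $z_j\in\{1,\dots,\rho\}$. Divide the execution into $\rho+h$ frames of $6\lambda$ rounds each. Node $v$ announces its message for job $j$, tagged with $j$, in frame $z_j+t_j(v)$. This respects the order within each job, so it is valid provided that no node has more than $6\lambda$ messages in one frame.

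For independent uniform delays, the number of messages of a given node in a given frame is a sum of independent indicators with mean at most $C/\rho\le\lambda$. By the Chernoff bound it exceeds $6\lambda$ with probability at most $2^{-6\lambda}\le n^{-6}$. This event is a test that the node can write down. There are at most $n(n^2+n)$ such tests, so Lemma~\ref{lem:derand} finds valid delays. The execution takes $6\lambda(\rho+h)=O(C+h\log n)$ rounds.
\end{proof}

\subsection{Building $h$-Tree Collections}

\begin{lemma}\label{lem:trees}
Let $S$ be $h$-exact and known to all nodes, with $1\le h\le n$. An $h$-tree collection for $S$ can be built in $O(n+h\log n)$ rounds. Afterwards each sweep takes $O(|S|+h\log n)$ rounds.
\end{lemma}
\begin{proof}
Every node announces its estimates for the sources in $S$. Fix $b\in S$, and call $v$ \emph{eligible} if $d(b,v)$ is finite and its second coordinate $t(v)$ is at most $h$. An eligible node $v\ne b$ chooses as its parent the smallest in-neighbor $u$ with
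\[
d(b,u)+(w(u,v),1)=d(b,v),
\]
if there is one. Such a parent is eligible and has $t(u)=t(v)-1$. Let $T_b$ consist of the nodes whose chain of parents reaches $b$. Since $d(b,b)=(0,0)$, each $v\in T_b$ has $\depth_b(v)=t(v)$ and $\ell_b(v)=d(b,v)$.

To decide membership, we run one job for each $b$, in which every eligible $v$ announces at time $t(v)$ whether it belongs to $T_b$. The nodes then announce their parents. By Lemma~\ref{lem:schedule}, all of this takes $O(n+h\log n)$ rounds.

Let $v\ne b$ have $\hops(b,v)\le h$. The estimates at $v$ and at its predecessor on a shortest path are exact, so $v$ has a parent $u$. Then
\[
\delta(b,v)\le\delta(b,u)+(w(u,v),1)\le d(b,u)+(w(u,v),1)=\delta(b,v),
\]
which gives $\hops(b,u)=\hops(b,v)-1$. By induction on the number of hops, $v\in T_b$ and $\ell_b(v)=\delta(b,v)$.

Finally, a sweep consists of one job for each $b$, with times $\depth_b(v)$ or $h-\depth_b(v)$. We prepare these two patterns once, using Lemma~\ref{lem:schedule} with $C=|S|$.
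\end{proof}

\end{document}
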